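\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{claim*}{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\wh}{\widehat}
\newcommand{\Strong}{\mathsf{Strong}}
\newcommand{\Weak}{\mathsf{Weak}}

\begin{document}

\title[The Erd\H{o}s--Moser problem beyond powers of the logarithm]{The Erd\H{o}s--Moser sum-free set problem beyond powers of the logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for some absolute $c>0$, every sufficiently large finite set $A$ of integers has a subset of size at least $\exp(c(\log\log|A|)^2)$ in which no two distinct elements sum to an element of $A$.
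\end{abstract}

\maketitle

\section{Introduction}

For a set $S$ of integers the \textbf{restricted sumset} is $S\wh{+}S:=\{s+s':s,s'\in S,\ s\neq s'\}$, and for a finite set $A$ of integers we put
\[
M(A):=\max\{|S|:S\subset A\text{ and }(S\wh{+}S)\cap A=\emptyset\}.
\]
Erd\H{o}s and Moser \cite{Erd} asked how small $M(A)$ can be when $|A|$ is given. Our reference for the basic tools of the subject is \cite{TV}.

The best construction known is in \cite{Ruz}.

\begin{theorem}[Ruzsa]\label{thm.ruz}
There are sets of integers $A$ of every size with $M(A)=\exp(O(\sqrt{\log|A|}))$.
\end{theorem}

Lower bounds of order $\log|A|$ are due to Klarner (see \cite{Erd}), Choi \cite{Cho} and Ruzsa \cite{Ruz}. Sudakov, Szemer\'edi and Vu \cite{SSV} proved that $M(A)/\log|A|\to\infty$, and the rate was improved by Dousse \cite{Dou} and Shao \cite{Sha}. Sanders \cite{San} then obtained $M(A)\geq\log^{1+c}|A|$ for an unspecified $c>0$. Beker \cite{Bek} found a second proof, valid for any $c<1/68$, and Yao Zhi \cite{Zhi} has extended this to any $c<1/36$. Sanders \cite[\S2]{San} asked whether $M(A)=\log^{2+\Omega(1)}|A|$, and Green \cite[Problem 2]{Gre} whether $M(A)\geq\log^{100}|A|$ for large $A$. The answer to both questions is yes.

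\begin{theorem}\label{thm.main}
There is an absolute $c>0$ such that every sufficiently large finite set of integers $A$ has
\[
M(A)\geq\exp(c(\log\log|A|)^2)=(\log|A|)^{c\log\log|A|}.
\]
\end{theorem}

This still falls well short of Theorem \ref{thm.ruz}. We have not been able to decide whether Ruzsa's bound is sharp, or even whether $M(A)\geq\exp(\log^{\Omega(1)}|A|)$. The step which limits our argument is identified at the end of \S\ref{sec.mod}.

After a comparison with earlier work in \S\ref{sec.old}, we reduce Theorem \ref{thm.main} in \S\ref{sec.over} to a proposition about abelian groups of odd order. Its proof is sketched in a model setting in \S\ref{sec.mod} and given in full in \S\S\ref{sec.bohr}--\ref{sec.spread}.

\section{Overview of earlier strategies}\label{sec.old}

The strategy of \cite{SSV} is to find about $\log|A|/\log\log|A|$ sets of size $k$, at different scales, whose union has restricted sumset disjoint from $A$. Each is found by using Tur\'an's theorem and the theorems of Balog--Szemer\'edi--Gowers and Freiman to pass to a dense subset of a progression, and then locating in that subset $k$ points together with all their midpoints. The papers \cite{Dou,Sha,Bek,Zhi} improve the last step. Random sets show that it cannot give $k$ larger than $O(\log|A|)$ (see \cite[\S2]{San}), so this route stops at $\log^2|A|$.

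Sanders replaces the last step by an argument which follows the density of $A$ along the dilates $S,2\cdot S,\dots,2^r\cdot S$ of a structured set $S$. He covers $S$ by random approximate subgroups on which $A$ is uniform at all these dilations simultaneously. This requires $|A|\geq\exp((kr)^{O(1)})$.

We take from \cite{SSV} the passage to a progression, and from \cite{San} the idea of following $A$ through successive doublings with the help of random structured sets. The difference is that we do not look for one structured set which serves for all the doublings. We change it repeatedly, and the main work is to recover the size lost in doing so. Like Beker, we rely on the spread sets and the sifting argument of Kelley and Meka \cite{KM}.

\section{Overview of the argument}\label{sec.over}

Let $G$ be a finite abelian group of odd order, so that each $x\in G$ has a unique half. A sequence $(A_t)_{t\geq0}$ of subsets of $G$ is a \textbf{$k$-chain} if, for every $t$, every $k$-element subset of $A_t$ contains distinct $x,y$ with $\frac12(x+y)\in A_{t+1}$. The example behind Theorem \ref{thm.ruz} is built from a similar sequence of balls in $\Z^d$. We shall show that a chain with a dense first term cannot die quickly.

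\begin{proposition}\label{prop.key}
Suppose that $P$ is a sufficiently large power of $2$; $G$ is an abelian group of odd order with $\log_2|G|\geq P^{1400}$; and $(A_t)_{t\geq0}$ is a $2^P$-chain in $G$ with $|A_0|\geq2^{-P}|G|$. Then $A_t\neq\emptyset$ for all $t\leq P^{\log_2P}$.
\end{proposition}

No attempt has been made to optimise the exponents. We use Tur\'an's theorem in the following form, which is the theorem of Motzkin and Straus \cite{MS} applied to the complementary graph.

\begin{lemma}\label{lem.turan}
Suppose that a finite graph has no independent set of size $k$, and $\mu$ is a non-negative function on its vertices. Then, summing over ordered pairs of adjacent vertices,
\[
\sum_{x\sim y}\mu(x)\mu(y)\geq\frac1k\Big(\sum_x\mu(x)\Big)^2-\sum_x\mu(x)^2.
\]
\end{lemma}

The order on the integers enters through a greedy argument. Write $I_j:=[2^j,2^{j+1})$.

\begin{lemma}\label{lem.scales}
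Suppose that $A$ is a set of $n$ positive integers with $M(A)<k$. Then $A$ meets at most $k(\log_2n+4)$ of the intervals $I_j$.
\end{lemma}

\begin{proof}
If not, then by using every $(\lceil\log_2n\rceil+3)$th interval that $A$ meets we find $a_1,\dots,a_k\in A$ with $a_{i+1}\geq4na_i$. We choose $s_i\in A\cap[a_i,2a_i]$ in turn. Start at $a_i$, and whenever the current element $a$ has $a+s_j\in A$ for some $j<i$, move to $a+s_j$. There are fewer than $n$ moves, each of length at most $a_i/2n$, so we stop at some $s_i\leq2a_i$. The $s_i$ are distinct and $s_i+s_j\notin A$ for $j<i$, contradicting $M(A)<k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Replacing $A$ by $-A$ if necessary and then discarding the non-positive elements does not increase $M(A)$, so we may assume that $A$ consists of $n$ positive integers, with $n$ large. Let $P$ be the largest power of $2$ with $P^{1401}\leq\log_2n$, and put
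\[
r:=P^{\log_2P}\quad\text{and}\quad k:=\lfloor\sqrt r\rfloor=\exp(\Omega((\log\log n)^2)).
\]
Suppose for a contradiction that $M(A)<k$.

By Lemma \ref{lem.scales}, $A$ meets at most $r$ of the intervals $I_j$. Choose $j$ so that $A':=A\cap I_j$ is as large as possible. Then $|A'|\geq n/r$, and $A\cap I_{j+t_0}=\emptyset$ for some $1\leq t_0\leq r$. By Lemma \ref{lem.turan} at least $|A'|^2/2k$ ordered pairs from $A'$ have their sum in $A\cap I_{j+1}$, a set of size at most $|A'|$. By the Cauchy--Schwarz inequality there are at least $|A'|^3/4k^2$ solutions to $a_1+a_2=a_3+a_4$ in $A'$. The Balog--Szemer\'edi--Gowers theorem \cite[\S2.5]{TV} then gives $A''\subset A'$ with $|A''|\geq k^{-O(1)}|A'|$ and $|A''+A''|\leq K|A''|$, where $K=k^{O(1)}$.

By Sanders' Bogolyubov--Ruzsa lemma \cite[Theorem 1.1]{SanBR}, $2A''-2A''$ contains a proper generalised arithmetic progression $Q$ of dimension $O(\log^62K)$ and size at least $\exp(-O(\log^72K))|A''|$. Pl\"unnecke's inequality \cite[\S6.5]{TV} gives $|A''-Q|\leq K^5|A''|$, so $A''$ has density at least $K^{-5}$ in some translate of $Q$. Partition this translate into arithmetic progressions parallel to its longest side. Since $\log K=O(\log^2P)$, we obtain a progression $\{a+iq:0\leq i<L\}$ with $\log_2L\geq P^{1400}$ in which $A'$ has density at least $K^{-5}\geq2^{1-P}$.

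Let $N\in\{L,L+1\}$ be odd, and let $A_t$ be the image in $\Z/N\Z$ of
\[
\{0\leq i<L:2^t(a+iq)\in A\cap I_{j+t}\}.
\]
Any $2k$ members of this set include $k$ of the same parity. Since $M(A)<k$, two of these, say $i\neq i'$, have
\[
2^{t+1}\Big(a+\frac{i+i'}{2}q\Big)=2^t(a+iq)+2^t(a+i'q)\in A\cap I_{j+t+1}.
\]
Thus $(A_t)_t$ is a $2k$-chain, and so a $2^P$-chain. It has $|A_0|\geq2^{-P}N$ and $A_{t_0}=\emptyset$, contradicting Proposition \ref{prop.key}.
\end{proof}

\section{A model for Proposition \ref{prop.key}}\label{sec.mod}

Measures on $G$ are identified with non-negative functions. We write $\mu(f):=\sum_x\mu(x)f(x)$ and $\mu(S):=\mu(1_S)$, and $m_S$ is the uniform probability measure on a non-empty set $S$. The rest of this section is a sketch, and none of the later proofs depend on it.

Take $G=\F_3^n$, and think of `dense' as meaning density $2^{-O(P)}$. If $A_t$ is dense in an affine subspace $U$, then the methods of \cite{KM} show that $A_{t+1}$ is dense in an affine subspace of codimension $P^{O(1)}$ in $U$. Simple iteration of this lasts for fewer than $n$ steps. We want to make $T$ steps at the cost in codimension of one.

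To this end we construct a \emph{random} affine subspace $V\subset U$, of codimension $P^{O(1)}$, in which $A_{t+T}$ is dense and for which
\begin{equation}\label{eqn.model}
\E\,m_V(f)^\epsilon\leq K\,m_U(f)^\epsilon
\end{equation}
whenever $f\geq0$ depends on at most $w$ linear forms. Here $w$ and $\epsilon^{-1}$ are $P^{O(1)}$, and the law of $V$ does not depend on $f$. There are three steps, which are repeated in a cycle.

\medskip\noindent\textbf{STEP I} (Composing). If $K=1+1/P$ then we can use the construction $P$ times in succession and keep $K\leq3$. This multiplies the time by $P$, but it does the same to the codimension.

\medskip\noindent\textbf{STEP II} (Merging). Let $\mu$ be the law of a random point of $A_{t+PT}$ in the final subspace. A crude version of \eqref{eqn.model}, valid for all $f$, shows that most of $\mu$ is bounded by $2^Dm_U$, with $D$ much smaller than $w$. Much of $\mu$ is therefore a mixture of sets, each spread in the sense of Kelley and Meka in some affine subspace $W$ of codimension at most $w$. By Tur\'an's theorem, for typical $y$ drawn from $\mu$, the set $A_{t+PT+1}$ is dense in $\frac12\cdot(y+W)$ for a proportion $2^{-O(P)}$ of the $W$. These are the new subspaces. Their codimension is at most $w$, whatever happened before. The selection of $W$ costs a factor $2^{O(P)}$, but this falls inside the $\epsilon$th power, so \eqref{eqn.model} holds with $K=O(1)$.

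\medskip\noindent\textbf{STEP III} (Blocking). It remains to bring $K$ back to $1+1/P$. Draw $V_1$ inside $U_1:=U$, let $U_2\subset U_1$ be a random translate of $V_1$, draw $V_2$ inside $U_2$, and so on, starting from time $t$ on each occasion. The means of $f$ on $V_j$ and on $U_j$ agree unless some combination of its $w$ linear forms is constant on $U_{j+1}$ but not on $U_j$. This happens for at most $w$ values of $j$. We output $V_j$ for a random $j$ from a much longer range, and handle the rare bad $j$ by the Cauchy--Schwarz inequality. This replaces $\epsilon$ by $\epsilon/2$.

\medskip
Each cycle multiplies $T$ by $P$ and halves $\epsilon$. Since $\epsilon^{-1}$ has to remain below a power of $\log|G|$, there is room for only $O(\log\log|G|)$ cycles. This is what determines the shape of Theorem \ref{thm.main}, and we do not know how to avoid it.

\section{Translating the model}\label{sec.bohr}

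From now on $P$, $G$ and $(A_t)_t$ are as in Proposition \ref{prop.key}, and inequalities which hold for large $P$ are used without comment. Put
\[
D:=P^7,\qquad w:=D^{11},\qquad\kappa:=2^{-10P},
\]
so that $\log_2|G|\geq w^{17}$. All random variables take finitely many values.

Write $\T:=\R/\Z$ and $e(\xi):=\exp(2\pi\mathrm{i}\xi)$. Let $\|\cdot\|$ denote distance to $0$ in $\T$, and the maximum of this over coordinates in $\T^w$. Characters are homomorphisms $\gamma:G\to\T$, and $\wh f(\gamma):=\sum_xf(x)e(-\gamma(x))$. Convolutions and $\ell_p$-norms on $G$ use counting measure.

A \textbf{Bohr set} of \textbf{rank} $d\geq1$ is specified by characters $\gamma_1,\dots,\gamma_d$ and radii $\rho_1,\dots,\rho_d>0$, which are regarded as part of it:
\[
B=\{x\in G:\|\gamma_i(x)\|\leq\rho_i\text{ for all }i\}.
\]
Its \textbf{complexity} is $h(B):=\max\{d,\log_2\rho_1^{-1},\dots,\log_2\rho_d^{-1}\}$. Multiplying all radii by $s$ gives the \textbf{dilate} $B_s$, and $B_s+B_{s'}\subset B_{s+s'}$. Following Bourgain \cite{Bou}, $B$ is \textbf{regular} if
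\[
1-100d|s|\leq|B_{1+s}|/|B|\leq1+100d|s|\quad\text{whenever }|s|\leq1/100d.
\]
The images $2\cdot B$ and $\frac12\cdot B$ of $B$ under doubling and halving are Bohr sets with the same rank and radii as $B$. They are regular when $B$ is, and these operations commute with dilation.

\begin{lemma}[Basic properties of Bohr sets]\label{lem.bohr}
Suppose that $B$ is a Bohr set of rank $d$. Then
\begin{enumerate}
\item\label{pt.size} $|B|\geq2^{-h(B)^2}|G|$;
\item\label{pt.reg} $B_s$ is regular for some $s\in[\frac12,1]$;
\item\label{pt.inv} if $B$ is regular and $v\in B_s$ then $\|m_{v+B}-m_B\|_1\leq200ds$, and every character $\gamma$ has $|\wh{m_B}(\gamma)|\,\|\gamma(v)\|\leq50ds$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two parts are standard; the proofs in \cite[\S4.4]{TV} apply equally to unequal radii. The first bound in (\ref{pt.inv}) is trivial for $s>1/100d$, and otherwise follows from $(v+B)\setminus B\subset B_{1+s}\setminus B$. It implies the second, since $|1-e(\xi)|\geq4\|\xi\|$.
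\end{proof}

A \textbf{$u$-refinement} of $B$ is a Bohr set obtained from some $B_s$, with $2^{-u}\leq s\leq1$, by adjoining at most $u$ characters, each with radius at least $2^{-u}$. If $E$ is a $u$-refinement of $B$ then $h(E)\leq h(B)+u$; $E_s\subset B_s$ for all $s$; and every $u'$-refinement of $E$ is a $(u+u')$-refinement of $B$.

Every Bohr set below has rank at most $w^8$. In particular $10^4d\leq2^P$, and if $B$ is regular then
\begin{equation}\label{eqn.reg}
|B_{1+4\kappa}\setminus B_{1-4\kappa}|\leq2^{-9P}|B|.
\end{equation}

A \textbf{cell} is a translate $U=x+B$ of a regular Bohr set, and $h(U):=h(B)$. Cells are not closed under taking midpoints. To allow for this we write $\lambda_U$ for the law of $x+\frac12(b+b')$, where $b\in B$ and $b'\in B_{1+\kappa}$ are uniform and independent.

A \textbf{weight} is any function $G\to[2^{-D},1]$. A \textbf{test} is a weight of the form $F\circ\theta$, where $\theta:G\to\T^w$ is a homomorphism and $F:\T^w\to[2^{-D},1]$ is $2^{2w}$-Lipschitz. A random cell $V$ is \textbf{$(\epsilon,K)$-dominated} by a probability measure $\lambda$ if
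\begin{align*}
\E\,m_V(f)^\epsilon&\leq K\lambda(f)^\epsilon&&\text{for all tests $f$, and}\\
\E\,m_V(f)^\epsilon&\leq2^{2P}\lambda(f)^\epsilon&&\text{for all weights $f$.}
\end{align*}

\section{Proof of Proposition \ref{prop.key}}\label{sec.pf}

For an integer $1\leq i\leq P$, a cell $U$ is \textbf{$(t,i)$-admissible} if
\[
h(U)\leq iw^7\quad\text{and}\quad m_U(A_t)\geq2^{-2P-i}.
\]
The index $i$ only provides room for the induction. We alternate between two statements.

\medskip\noindent$\Strong(T,\epsilon,i)$: for every $t$ and every $(t,i)$-admissible cell $U$ there is a random cell $V$ which is $(\epsilon,1+1/P)$-dominated by $m_U$ and always has
\[
V\subset U,\qquad h(V)\leq h(U)+w^6,\qquad m_V(A_{t+T})\geq2^{-2P-i}.
\]

\noindent$\Weak(T,\epsilon,i)$: for every $t$ and every $(t,i)$-admissible cell $U=x+B$ there is a random pair $(E,V)$, where $E$ is a regular $w$-refinement of $B$ and $V$ is a translate of $\frac12\cdot E$, such that $V$ is $(\epsilon,25)$-dominated by $\lambda_U$ and always has
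\[
V\subset x+\tfrac12\cdot B_3,\qquad m_V(A_{t+T})\geq2^{-2P}.
\]

The first lemma below corresponds to Steps I and II and is proved in \S\ref{sec.merge}. The second corresponds to Step III and is proved in \S\ref{sec.block}.

\begin{lemma}\label{lem.merge}
Suppose that $P^{-4}\leq\epsilon\leq P^{-3}$; $1\leq i<P$; and $\Strong(T,\epsilon,i+1)$ holds. Then $\Weak(PT+1,\epsilon,i)$ holds.
\end{lemma}

\begin{lemma}\label{lem.block}
Suppose that $0<\epsilon\leq P^{-3}$; $1\leq i<P$; and $\Weak(T,\epsilon,i+1)$ holds. Then $\Strong(T,\epsilon/2,i)$ holds.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop.key}]
Suppose that $A_{t_0}=\emptyset$ for some $t_0\leq P^{\log_2P}$. Replacing all later terms by $\emptyset$ leaves a $2^P$-chain, so we may assume that they are empty too.

Put $T_0:=0$ and $T_{j+1}:=PT_j+1$. Taking $V=U$ shows that $\Strong(0,P^{-3},P)$ holds. By Lemmas \ref{lem.merge} and \ref{lem.block} and induction,
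\[
\Strong(T_j,2^{-j}P^{-3},P-2j)\text{ holds for all }0\leq j\leq J:=\log_2P+1.
\]
The group $G$ is a regular Bohr set of complexity $1$, defined by the zero character with radius $1$, and so it is $(0,P-2J)$-admissible. Hence $A_{T_J}\neq\emptyset$. This is a contradiction since $T_J\geq P^{\log_2P}$.
\end{proof}

\section{Merging}\label{sec.merge}

Here we prove Lemma \ref{lem.merge}. We need the following decomposition, which is proved in \S\ref{sec.spread}.

\begin{lemma}\label{lem.struct}
Suppose that $B$ is a regular Bohr set with $h(B)\leq Pw^7$, and $\mu_1\leq2^{D+1}m_B$ is a probability measure. Then there is a random pair of non-empty sets $S\subset W$ such that
\begin{enumerate}
\item $\E\,m_S\leq2\mu_1$;
\item $W$ is always a translate of a regular $w$-refinement of $B$, and $W-W\subset B_{\kappa/2}$;
\item for every value of $(S,W)$ and every $X\subset G$, the inequality
\begin{equation}\label{eqn.sample}
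m_S(X-y)\leq40\,m_W(X-y)+2^{-2P}
\end{equation}
fails for at most $2^{-2D}|B|$ elements $y\in B$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem.merge}]
Let $U$ be $(t,i)$-admissible. Translating all terms of the chain by the same element, we may assume that $U=B$ is a Bohr set. Put $\alpha:=m_B(A_t)\geq2^{-2P-i}\geq2^{-3P}$ and $t':=t+PT$.

\medskip\noindent\emph{Composition.}
Let $C=B_s$ be regular, with $2^{-3w-1}\leq s\leq2^{-3w}$, and put
\[
Z:=\{z\in B_{1-\kappa}:m_{z+C}(A_t)\geq\alpha/2\}.
\]
Since $\sum_{z\in B_{1+\kappa}}m_{z+C}(A_t\cap B)=\alpha|B|$, it follows from \eqref{eqn.reg} that $|Z|\geq\alpha|B|/4$. Both $Z$ and $Z+C$ lie in $B$, so
\begin{equation}\label{eqn.Z}
m_Z\leq2^{3P+2}m_B\quad\text{and}\quad m_Z*m_C\leq2^{3P+2}m_B.
\end{equation}
For $z\in Z$, start from $z+C$ at time $t$ and apply $\Strong(T,\epsilon,i+1)$ a total of $P$ times, each time to the cell just produced. The cells remain admissible with index $i+1$ because $3w+1+Pw^6\leq w^7$. The result is a random cell $V_z\subset z+C$ with $m_{V_z}(A_{t'})\geq2^{-3P}$. Taking conditional expectations one application at a time,
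\begin{equation}\label{eqn.comp}
\E\,m_{V_z}(f)^\epsilon\leq K\,m_{z+C}(f)^\epsilon,
\end{equation}
where $K=(1+1/P)^P\leq2.8$ for tests and $K=2^{2P^2}$ for weights.

Call a weight $f$ a \textbf{local test} if for each $z\in Z$ there is a test $f_z$ with $f_z\leq f\leq2f_z$ on $z+C$. For these \eqref{eqn.comp} holds with $K=2.8\cdot2^\epsilon$.

Choose $z\in Z$ uniformly, then $V_z$, and then a uniform element of $A_{t'}\cap V_z$. Let $\mu_0$ be the law of this element. By concavity $\mu_0(f^\epsilon)\leq\E(2^{3P}m_{V_z}(f))^\epsilon$. Combining this with \eqref{eqn.comp}, concavity again, \eqref{eqn.Z} and $\epsilon\leq P^{-3}$ gives
\begin{align}
\mu_0(f^\epsilon)&\leq3\,m_B(f)^\epsilon&&\text{for all local tests $f$,}\label{eqn.loc}\\
\mu_0(f^\epsilon)&\leq2^{2P^2+1}m_B(f)^\epsilon&&\text{for all weights $f$.}\label{eqn.all}
\end{align}

\medskip\noindent\emph{Decomposition.}
The set $H:=\{y\in B:\mu_0(y)>2^D/|B|\}$ has $m_B(H)\leq2^{-D}$. Since $\epsilon D\geq P^3$, taking $f=\max\{1_H,2^{-D}\}$ in \eqref{eqn.all} gives
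\[
\mu_0(H)\leq2^{2P^2+1-\epsilon(D-1)}\leq\tfrac12.
\]
Let $\mu_1$ be $\mu_0$ conditioned on the complement of $H$, so that $\mu_1\leq2\mu_0$ and $\mu_1\leq2^{D+1}m_B$. Take $(S,W)$ from Lemma \ref{lem.struct} and put $\mu:=\E\,m_S$ and $\nu:=\E\,m_W$. Then
\[
\mu\leq4\mu_0\quad\text{and}\quad\mu\leq2^{D+2}m_B,
\]
and $\mu$ is supported on $A_{t'}\cap B$. Every point of $W$ differs from every point of $S$ by an element of $B_{\kappa/2}$, and the same is true of every point of $V_z$ and the point $z$. Hence
\[
\nu*1_B\leq\mu*1_{B_{1+\kappa/2}}\leq4\mu_0*1_{B_{1+\kappa/2}}\leq4m_Z*1_{B_{1+\kappa}}.
\]
By \eqref{eqn.reg} and \eqref{eqn.Z} it follows that
\begin{equation}\label{eqn.smooth}
\nu*m_B\leq2^{3P+5}\,m_B*m_{B_{1+\kappa}}.
\end{equation}

\medskip\noindent\emph{The new cell.}
Put $X:=2\cdot A_{t'+1}$ and $Y_0:=\{y\in A_{t'}:\mu(X-y)<2^{-P-2}\}$. Join distinct elements of $Y_0$ when their sum lies in $X$. By the chain property this graph has no independent set of size $2^P$, so Lemma \ref{lem.turan} gives
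\[
2^{-P}\mu(Y_0)^2-\|\mu\|_\infty\mu(Y_0)\leq2^{-P-2}\mu(Y_0).
\]
Lemma \ref{lem.bohr}\,(\ref{pt.size}) gives $|B|\geq2^w$, whence $\mu(Y_0)\leq\frac14+2^{P+D+2-w}\leq\frac13$.

If $y$ is drawn from $\mu$ independently of $(S,W)$, then \eqref{eqn.sample} fails with probability at most $2^{2-D}$. By Markov's inequality, those $y$ for which it fails with conditional probability more than $2^{-2P}$ have $\mu$-measure at most $\frac16$. Remove them and $Y_0$ from the support of $\mu$ to leave a set $Y$ with $\mu(Y)\geq\frac12$. For $y\in Y$,
\[
2^{-P-2}\leq\E\,m_S(X-y)\leq40\,\E\,m_W(X-y)+2^{1-2P}.
\]
Therefore $\E\,m_W(X-y)\geq2^{-P-9}$, and so
\begin{equation}\label{eqn.good}
\P\big(m_W(X-y)\geq2^{-P-10}\big)\geq2^{-P-10}.
\end{equation}
Draw $y$ from $\mu$ conditioned on $Y$, then draw $W$ conditioned on the event in \eqref{eqn.good}, and put $V:=\frac12\cdot(y+W)$. This is a translate of $\frac12\cdot E$ for a regular $w$-refinement $E$ of $B$. It lies in $\frac12\cdot B_3$, because $y\in B$ and $W\subset S+B_{\kappa/2}\subset B_2$. Moreover $m_V(A_{t'+1})=m_W(X-y)\geq2^{-2P}$.

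\medskip\noindent\emph{Domination.}
Write $\E_W$ for expectation with respect to the unconditioned law of $W$. Given a weight $f$, define weights
\[
f_W(y):=m_{\frac12\cdot(y+W)}(f)\quad\text{and}\quad g(y):=\E_Wf_W(y)=\sum_{y'}\nu(y')f\big(\tfrac12(y+y')\big).
\]
By \eqref{eqn.smooth} we have $m_B(g)\leq2^{3P+5}\lambda_U(f)$.

Suppose first that $f=F\circ\theta$ is a test. Then so is $g$, since it is an average of translates of $F$ composed with the homomorphism $y\mapsto\theta(\frac12y)$. By \eqref{eqn.good}, the expectation of $m_V(f)$ given $y$ is at most $2^{P+10}g(y)$. Concavity and \eqref{eqn.loc} now give
\[
\E\,m_V(f)^\epsilon\leq2\cdot2^{(P+10)\epsilon}\mu(g^\epsilon)\leq24\cdot2^{(4P+15)\epsilon}\lambda_U(f)^\epsilon\leq25\lambda_U(f)^\epsilon.
\]
For a general weight we use the following.

\begin{claim*}
For every weight $f$ and every value of $W$, the function $f_W$ is a local test.
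\end{claim*}

\begin{proof}
Suppose that $W$ is a translate of $E$. Let $\theta:G\to\T^w$ list the characters adjoined to form $E$, padded with zeros. If $y,y'\in z+C$ then $y-y'\in E_u$, where $u=2^{1-2w}+2^w\|\theta(y)-\theta(y')\|$. By Lemma \ref{lem.bohr}\,(\ref{pt.inv}),
\[
|f_W(y)-f_W(y')|\leq2^Pu\leq2^{-D}+2^{2w}\|\theta(y)-\theta(y')\|.
\]
The function
\[
F_z(\xi):=\min\Big\{1,\min_{y'\in z+C}\big(f_W(y')+2^{2w}\|\xi-\theta(y')\|\big)\Big\}
\]
is $2^{2w}$-Lipschitz and takes values in $[2^{-D},1]$. On $z+C$ it satisfies $F_z\circ\theta\leq f_W\leq F_z\circ\theta+2^{-D}\leq2F_z\circ\theta$, as required.
\end{proof}

The joint law of the pair $(y,W)$ defining $V$ is at most $2^{P+11}$ times the product of $\mu$ with the unconditioned law of $W$. By the claim, \eqref{eqn.loc} and concavity,
\[
\E\,m_V(f)^\epsilon\leq2^{P+11}\E_W\,\mu(f_W^\epsilon)\leq12\cdot2^{P+11}m_B(g)^\epsilon\leq2^{2P}\lambda_U(f)^\epsilon
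\]
for every weight $f$. Thus $V$ is $(\epsilon,25)$-dominated by $\lambda_U$.
\end{proof}

\section{Blocking}\label{sec.block}

We turn to Lemma \ref{lem.block}. Two features were suppressed in the sketch. The dimension count has to be replaced by a count of subset sums, and, since $A_t$ need not be dense in a random cell, we weight each cell by the density of $A_t$ in it.

\begin{proof}[Proof of Lemma \ref{lem.block}]
Put $l:=w^3$, $\delta:=2^{-5w^2}$ and $\sigma:=\delta^3$. Let $U=U_0=x_0+B^0$ be $(t,i)$-admissible, and put $\alpha=\alpha_0:=m_U(A_t)\geq2^{-3P}$ and $E^0:=B^0$. For $j=1,\dots,l$ in turn we do the following, using fresh randomness each time.
\begin{enumerate}
\item Choose $s\in[\sigma/2,\sigma]$ with $E^{j-1}_s$ regular, and put $B^j:=2\cdot E^{j-1}_s$.
\item Draw $x_j$ uniformly from $x_{j-1}+B^{j-1}_{1-\kappa}$. Put $U_j:=x_j+B^j$ and $\alpha_j:=m_{U_j}(A_t)$.
\item If $\alpha_j\geq\alpha/2$, call $j$ \textbf{active} and draw $(E^j,V_j)$ by applying $\Weak(T,\epsilon,i+1)$ to $U_j$ at time $t$. Otherwise put $E^j:=B^j$.
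\end{enumerate}
Each stage increases the complexity by at most $16w^2$, so all complexities are at most $h(U)+w^6$. In particular $U_j$ is indeed $(t,i+1)$-admissible when $j$ is active.

Put $N_j:=E^{j-1}_{3\sigma}$ for $1\leq j\leq l+1$. For $1\leq j\leq l$ we have
\[
N_{j+1}\subset B^j\subset N_j\subset B^{j-1}_\kappa\quad\text{and}\quad\tfrac12\cdot B^j_3\subset N_j.
\]
Hence $U_j$, the support of $\lambda_{U_j}$, and $V_j$ (when defined) all lie in $x_j+N_j\subset U_{j-1}\subset U$.

Let $\mathcal H_j$ be the history up to the end of stage $j$. Given $\mathcal H_{j-1}$, each of $m_{U_j}$ and $\lambda_{U_j}$ is the translate by $x_j$ of a fixed probability measure on $N_j$. Their conditional expectations are therefore supported on $U_{j-1}$ and bounded by $|B^{j-1}_{1-\kappa}|^{-1}$, so by \eqref{eqn.reg} they are at most $(1+2^{-8P})m_{U_{j-1}}$. Iterating, $\E(m_{U_{j'}}\mid\mathcal H_j)\leq(1+2^{-7P})m_{U_j}$ for $0\leq j\leq j'\leq l$. Applying this to $A_t$ and to its complement gives the first of the following inequalities, and the second comes from the same iteration:
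\begin{equation}\label{eqn.mart}
|\E(\alpha_{j'}\mid\mathcal H_j)-\alpha_j|\leq2^{-7P}\quad(j\leq j'),\qquad\E\,\lambda_{U_j}\leq2m_U\quad(j\geq1).
\end{equation}

Let $a_j:=\alpha_j$ if $j$ is active and $a_j:=0$ otherwise. By \eqref{eqn.mart}, $\E\,a_j\geq\alpha/2-2^{-7P}\geq\alpha/4$, so $\Sigma:=\sum_{j=1}^l\E\,a_j\geq l\alpha/4$. Define a probability measure $\P^*$ on pairs consisting of an index $j$ and a history by
\[
\E^*\Phi_j:=\Sigma^{-1}\sum_{j=1}^l\E(a_j\Phi_j).
\]
It is supported on active indices, and we let $V$ be $V_j$ under $\P^*$. Then $V\subset U$, $h(V)\leq h(U)+w^6$ and $m_V(A_{t+T})\geq2^{-2P}$, so only the domination remains to be checked.

By \eqref{eqn.mart},
\begin{equation}\label{eqn.star}
\E^*\lambda_{U_j}\leq8\alpha^{-1}m_U\leq2^{3P+3}m_U.
\end{equation}
Since $a_j$ is determined before $V_j$ is drawn, the domination in $\Weak$ and concavity give
\begin{equation}\label{eqn.moment}
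\E^*m_V(f)^\epsilon\leq K\,\E^*\lambda_{U_j}(f)^\epsilon\leq2K\,m_U(f)^\epsilon,
\end{equation}
where $K=25$ for tests and $K=2^{2P}$ for weights. By the Cauchy--Schwarz inequality every weight has $\E^*m_V(f)^{\epsilon/2}\leq2^{P+1}m_U(f)^{\epsilon/2}$, which is more than we need.

Now fix a test $f=F\circ\theta$ and put $H:=2^{3w}$. Convolving $F$ with the Fej\'er kernel of degree $H$ in each variable changes it by $O(2^{2w}wH^{-1}\log H)$, which is at most $2^{-D}$. So $f$ is uniformly within $2^{-D}$ of a sum
\begin{equation}\label{eqn.fejer}
\sum_{n\in\{-H,\dots,H\}^w}c_n\,e(n\cdot\theta(x))\quad\text{with all }|c_n|\leq1.
\end{equation}
Let $\Gamma$ be the set of characters $n\cdot\theta$ occurring here. Call $j\in\{1,\dots,l\}$ \textbf{critical} if there is some $\gamma_j\in\Gamma$ with
\[
\max_{v\in N_j}\|\gamma_j(v)\|>\delta\quad\text{and}\quad\max_{v\in N_{j+1}}\|\gamma_j(v)\|\leq\delta/l.
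\]
Whether $j$ is critical is determined by $\mathcal H_j$.

\begin{claim*}
We have $\P^*(j\text{ is critical})\leq33/w$.
\end{claim*}

\begin{proof}
Fix a history. The characters $\gamma_j$, for $j$ critical, have distinct subset sums. Indeed, otherwise some $\gamma_j$ is a signed sum of fewer than $l$ earlier ones; as the sets $N_j$ decrease, this forces $\|\gamma_j\|\leq\delta$ on $N_j$, which is false. The subset sums take at most $(2lH+1)^w\leq2^{4w^2}$ values, so at most $4w^2$ indices are critical. By \eqref{eqn.mart},
\[
\sum_{j=1}^l\E(a_j1_{j\text{ critical}})\leq\sum_{j=1}^l\E(\alpha_l1_{j\text{ critical}})+2^{-7P}l\leq8w^2\alpha+2^{-7P}l.
\]
Dividing by $\Sigma\geq l\alpha/4$ proves the claim.
\end{proof}

\begin{claim*}
If $j$ is active and not critical then $m_{V_j}(f)\leq4\lambda_{U_j}(f)$.
\end{claim*}

\begin{proof}
Let $\gamma\in\Gamma$. If $\|\gamma\|\leq\delta$ on $N_j$, then $\wh{m_{V_j}}(\gamma)$ and $\wh{\lambda_{U_j}}(\gamma)$ are both within $2\pi\delta$ of $e(-\gamma(x_j))$.

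Otherwise, since $j$ is not critical, some $v\in N_{j+1}$ has $\|\gamma(v)\|>\delta/l$. As $2v\in E^j_{6\sigma}\subset B^j_{6\sigma}$, the element $v$ lies in the $6\sigma$-dilates of both $\frac12\cdot E^j$ and $\frac12\cdot B^j$. By Lemma \ref{lem.bohr}\,(\ref{pt.inv}), the uniform measures on these two Bohr sets have Fourier coefficients at $\gamma$ of size at most $2^P\sigma l/\delta\leq\delta$. Now $m_{V_j}$ is a translate of the first measure, and $\lambda_{U_j}$ is the convolution of the second with a probability measure. Their Fourier coefficients at $\gamma$ are therefore also at most $\delta$ in size.

In both cases $|\wh{m_{V_j}}(\gamma)-\wh{\lambda_{U_j}}(\gamma)|\leq4\pi\delta$. By \eqref{eqn.fejer},
\[
m_{V_j}(f)-\lambda_{U_j}(f)\leq2\cdot2^{-D}+2^{4w^2}\cdot4\pi\delta\leq3\cdot2^{-D},
\]
and the claim follows because $f\geq2^{-D}$.
\end{proof}

We use the second claim when $j$ is not critical, and the first claim with the Cauchy--Schwarz inequality when it is. By concavity, \eqref{eqn.star} and \eqref{eqn.moment},
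\begin{align*}
\E^*m_V(f)^{\epsilon/2}&\leq\big(4\,\E^*\lambda_{U_j}(f)\big)^{\epsilon/2}+(33/w)^{1/2}\big(\E^*m_V(f)^\epsilon\big)^{1/2}\\
&\leq\big(2^{(3P+5)\epsilon/2}+41w^{-1/2}\big)m_U(f)^{\epsilon/2}\leq(1+1/P)\,m_U(f)^{\epsilon/2}.
\end{align*}
The law of $V$ was defined without reference to $f$, so the lemma is proved.
\end{proof}

\section{Finding spread sets}\label{sec.spread}

It remains to prove Lemma \ref{lem.struct}. The methods of this section are known. We give the details because we need the radii of the adjoined characters to be independent of the radii of the Bohr set being refined.

We quote the almost-periodicity theorem of Croot and Sisask \cite{CS} in the form of \cite[Theorem 2.1]{SS}.

\begin{theorem}[Croot--Sisask]\label{thm.cs}
Suppose that $p\geq2$; $\eta\in(0,1)$; and $S,Y,C\subset G$ are non-empty with $|S+C|\leq K|S|$. Then there is a set $Q\subset C$ with $|Q|\geq(2K)^{-O(p\eta^{-2})}|C|$ such that
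\[
\|m_S*1_Y(\cdot+v)-m_S*1_Y\|_p\leq\eta|Y|^{1/p}\quad\text{for all }v\in Q-Q.
\]
\end{theorem}

As in \cite{SanBR} and \cite{SS}, a local form of Chang's lemma \cite{Cha} converts this into a statement about Bohr sets.

\begin{lemma}\label{lem.ap}
Suppose that $L\geq P$ is an integer; $B$ is a regular Bohr set of rank $d\leq2^L/100$; $S_2\subset B$ has $|S_2|\geq2^{-L}|B|$; and $S_1,Y\subset G$ are non-empty with $|Y|\leq2^L|S_1|$. Then there is a regular $O(L^4)$-refinement $B'$ of $B$ such that
\[
|m_{S_1}*m_{S_2}(Y+v)-m_{S_1}*m_{S_2}(Y)|\leq\tfrac14\quad\text{for all }v\in B'.
\]
\end{lemma}

\begin{proof}
Put $\phi:=m_{S_1}*m_{S_2}*1_{-Y}$, so that the quantity to be bounded is $|\phi(v)-\phi(0)|$. Let $C=B_s$ be regular, with $2^{-L-1}\leq s\leq2^{-L}$. Then $|S_2+C|\leq2|B|\leq2^{L+1}|S_2|$. Apply Theorem \ref{thm.cs} to $S_2$, $-Y$ and $C$, with $p=L$ and $\eta=1/32L$, to get $Q\subset C$ with $\tau:=|Q|/|C|\geq2^{-O(L^4)}$. By H\"older's inequality,
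\[
\|\phi(\cdot+v)-\phi\|_\infty\leq\eta(|Y|/|S_1|)^{1/L}\leq1/16L\quad\text{for all }v\in Q-Q.
\]
Hence the convolution $\psi$ of $\phi$ with $L$ copies of $m_Q*m_{-Q}$ has $\|\psi-\phi\|_\infty\leq\frac1{16}$.

Put $\Delta:=\{\gamma:|\wh{m_Q}(\gamma)|\geq\frac12\}$. The Cauchy--Schwarz inequality and Parseval's theorem give $|G|^{-1}\sum_\gamma|\wh\phi(\gamma)|\leq(|Y|/|S_1|)^{1/2}\leq2^{L/2}$. If $\|\gamma(v)\|\leq2^{-L}$ for all $\gamma\in\Delta$, then by Fourier inversion
\[
|\psi(v)-\psi(0)|\leq2^{L/2}\max\{2\pi2^{-L},2\cdot4^{-L}\}\leq\tfrac18,
\]
and so $|\phi(v)-\phi(0)|\leq\frac14$. It is enough to find a refinement consisting of such $v$.

Put $R:=\lfloor16\log(2/\tau)\rfloor+1=O(L^4)$. Call $\Lambda\subset\Delta$ independent if $|\wh{m_C}(\sum_{\gamma\in\Lambda}\omega_\gamma\gamma)|\leq3^{-R}$ for all non-zero $\omega\in\{-1,0,1\}^\Lambda$. Suppose that there is an independent $\Lambda$ of size $R$. Choose phases $\beta_\gamma$ so that $\cos2\pi(\gamma(x)-\beta_\gamma)$ has mean at least $\frac12$ on $Q$, and put
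\[
\Pi(x):=\prod_{\gamma\in\Lambda}\big(1+\tfrac14\cos2\pi(\gamma(x)-\beta_\gamma)\big).
\]
Expanding the product gives $m_C(\Pi)\leq2$, so $m_Q(\Pi)\leq2/\tau$. On the other hand $\log(1+u)\geq u-u^2$ for $|u|\leq\frac14$, so Jensen's inequality gives $\log m_Q(\Pi)\geq R/16$. This contradicts the choice of $R$.

A maximal independent set $\Lambda$ therefore has fewer than $R$ elements. By maximality every element of $\Delta$ is the sum of a $\{-1,0,1\}$-combination of $\Lambda$ and a character $\gamma'$ with $|\wh{m_C}(\gamma')|>3^{-R}$. By Lemma \ref{lem.bohr}\,(\ref{pt.inv}), any such $\gamma'$ has $\|\gamma'\|\leq2^{-L-1}$ on $C_{s'}$, where $s':=2^{-2L}3^{-R}$. Adjoin the characters of $\Lambda$ to $C_{s'}$, with radii $2^{-L-1}/R$, and pass to a regular dilate by Lemma \ref{lem.bohr}\,(\ref{pt.reg}).
\end{proof}

Following Kelley and Meka \cite{KM}, we say that a subset $S$ of a cell $W=x+E$ is \textbf{spread} in $W$ if $m_W(S)\geq2^{-2D}$, and $m_{W'}(S)\leq2m_W(S)$ for every translate $W'$ of a regular $D^9$-refinement of $E$. The next proof is their sifting argument, adapted to Bohr sets as in \cite{BS}. Asymmetric forms like the one here appear in \cite{FHHK} and \cite{Bek}.

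\begin{lemma}\label{lem.count}
Suppose that $S$ is spread in a cell $W=x+E$ with $h(E)\leq2Pw^7$; $C=E_s$ is regular, with $\kappa/2\leq s\leq\kappa$; and $X\subset G$. Then the set $\mathcal E$ of $y\in G$ for which \eqref{eqn.sample} fails has density at most $2^{-3D}$ in every translate of $C$.
\end{lemma}

\begin{proof}
Suppose not. After translating $S$, $W$ and $X$ we may assume that $W=E$ and $m_C(\mathcal E)>2^{-3D}$. Put
\[
\Phi(y):=m_S(X-y),\qquad\xi:=|X\cap E_{1+4\kappa}|/|E|,\qquad\tau:=40\xi+2^{-3P}.
\]
By \eqref{eqn.reg}, $m_E(X-y)\geq\xi-2^{-9P}$ for $y\in C$, so $\Phi\geq\tau$ on $\mathcal E\cap C$.

Let $C'=C_{s'}$ be regular, with $2^{-4D-1}\leq s'\leq2^{-4D}$. Let $u\in C$ and $v\in C'$ be uniform and independent, and put $q:=3D+1$. By Lemma \ref{lem.bohr}\,(\ref{pt.inv}), $u+v\in\mathcal E\cap C$ with probability at least $2^{-q}$. The set $Y:=\{y\in C+C':\Phi(y)\geq\tau/4\}$ has $|Y|\leq2|C|$, and
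\begin{equation}\label{eqn.sift}
\E\,\Phi(u+v)^q\big(1-2\cdot1_{G\setminus Y}(u+v)\big)\geq(\tau/2)^q-2(\tau/4)^q\geq(\tau/4)^q.
\end{equation}
Now $\Phi(u+v)=|S|^{-1}\sum_{b\in E_{1+\kappa}}1_X(b+u)1_S(b-v)$. For $b_1,\dots,b_q\in E_{1+\kappa}$ put
\[
S_1:=C\cap\bigcap_{j=1}^q(X-b_j)\quad\text{and}\quad S_2:=C'\cap\bigcap_{j=1}^q(b_j-S).
\]
Expand the $q$th power in \eqref{eqn.sift} and use $|E_{1+\kappa}|\leq2^{2D+1}|S|$. For some choice of $b_1,\dots,b_q$ the sets $S_1$ and $S_2$ are non-empty and
\[
m_C(S_1)\,m_{C'}(S_2)\big(1-2\,m_{S_1}*m_{S_2}(G\setminus Y)\big)\geq(2^{-2D-3}\tau)^q\geq2^{-7D^2}.
\]
In particular $m_C(S_1)$ and $m_{C'}(S_2)$ are at least $2^{-7D^2}$, and $m_{S_1}*m_{S_2}(Y)\geq\frac12$.

Apply Lemma \ref{lem.ap} to $C'$ with $L=8D^2$. It gives a regular $O(D^8)$-refinement $E'$ of $C'$, which is thus a $D^9$-refinement of $E$, such that $\rho:=m_{S_1}*m_{S_2}*m_{E'}$ has $\rho(Y)\geq\frac14$. Hence
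\[
\rho*m_S(X)=\rho(\Phi)\geq\tau/16>2\xi.
\]
However, $\rho*m_S$ is supported on $E_{1+4\kappa}$, and since $S$ is spread it is bounded pointwise by $\|m_{E'}*m_S\|_\infty\leq2/|E|$. So $\rho*m_S(X)\leq2\xi$, a contradiction.
\end{proof}

Finally we remove spread sets greedily; compare the graph decompositions of \cite{AFKLM}.

\begin{proof}[Proof of Lemma \ref{lem.struct}]
By \eqref{eqn.reg}, every non-empty $C\subset B_\kappa$ has
\begin{equation}\label{eqn.avg}
m_B\leq2\,m_{B_{1+\kappa}}*m_C.
\end{equation}
Suppose that $Z\subset B$ has $m_B(Z)\geq2^{-D-2}$. Take a regular $B_s$ with $\kappa/8\leq s\leq\kappa/4$. By \eqref{eqn.avg}, $Z$ has density at least $2^{-D-3}$ in some translate of $B_s$. Starting from this cell, pass to a translate of a regular $D^9$-refinement whenever doing so more than doubles the density of $Z$. After at most $D+3$ steps we reach a cell $W$ in which $S:=Z\cap W$ is spread. Its Bohr set lies in $B_{\kappa/4}$, and is a $w$-refinement of $B$ because $10P+3+(D+3)D^9\leq w$. Thus $(S,W)$ has the second property in the lemma. It has the third by Lemma \ref{lem.count} and \eqref{eqn.avg}.

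Now start with $\mu':=\mu_1$. While $\mu'$ has total mass at least $\frac12$, its support $Z$ has $m_B(Z)\geq2^{-D-2}$. Find $(S,W)$ as above, and subtract from $\mu'$ the largest multiple of $m_S$ that leaves it non-negative. The support shrinks each time, so the process ends. We obtain pairs $(S^{(j)},W^{(j)})$ and numbers $c_j>0$ with $\sum_jc_jm_{S^{(j)}}\leq\mu_1$ and $\sum_jc_j\geq\frac12$. Choosing the $j$th pair with probability proportional to $c_j$ gives $\E\,m_S\leq2\mu_1$, and the proof is complete.
\end{proof}

\end{document}
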